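\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\val}{\mathrm{val}}
\newcommand{\ess}{\mathrm{ess}}

\title{On hypersurfaces with ordinary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the nonrationality of every nodal hypersurface of even dimension $n\geqslant 4$ and degree $d\geqslant\max\{4,n/2+1\}$. The result extends to Fano hypersurfaces of these degrees having ordinary points of multiplicity $4,\ldots,d-2$, and to odd-dimensional ones without defect.
\end{abstract}

\maketitle

\section{Introduction.}

A very general Fano hypersurface\footnote{We work with complex projective varieties. A variety is ruled if it is birational to a product with $\mathbb{P}^1$.} of not too small degree is nonrational (see \cite{Ko95}, \cite{Sch19}). This says nothing about singular hypersurfaces: one node makes a cubic rational, and some nodal quartic 3-folds are rational too. For singular hypersurfaces and double solids, the known nonrational cases include:
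\begin{itemize}
\item factorial nodal quartic 3-folds (see \cite{Me04});
\item nodal hypersurfaces of index one and dimension at least $5$ (see \cite{Ch04}, \cite{dF21});
\item hypersurfaces of index one with ordinary points\footnote{A singular point is ordinary if its projectivized tangent cone is smooth.}, under assumptions of generality, small multiplicity or large dimension (see \cite{Pu01}, \cite{dF12}, \cite{Zh19});
\item hypersurfaces of index two satisfying conditions of general position (see \cite{Pu17});
\item factorial nodal quartic double solids (see \cite{CKPZ}).
\end{itemize}
The last case uses quantum cohomology, and the others use the Noether--Fano method.

Let $X\subset\mathbb{P}^{n+1}$ be a hypersurface of degree $d$, where
$$
n\geqslant 4,\qquad \max\{4,\,n/2+1\}\leqslant d\leqslant n+1,
$$
whose singular points are ordinary and have multiplicity at most $d-2$. Then $X$ is a terminal Fano variety of index $r=n+2-d\leqslant d$. Our main result is this.

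\begin{theorem}
\label{theorem:main}
Suppose that one of the following holds:
\begin{itemize}
\item $n$ is even, and $X$ has no triple points;
\item $n$ is odd, $b_{n+1}(X)=1$, and $X$ does not have both double and triple points.
\end{itemize}
Then $X$ is not ruled. In particular, it is nonrational.
\end{theorem}

In even dimension the number and the position of the singular points are arbitrary, and the index can be as large as $n/2+1$. A nodal hypersurface of degree $d\geqslant n+2$ has positive geometric genus, so we get the first claim of the abstract and the following classification.

\begin{corollary}
A singular nodal hypersurface in $\mathbb{P}^5$ or $\mathbb{P}^7$ is rational if and only if its degree is at most $3$.
\end{corollary}

\begin{example}
Let $n$ and $d$ be even, and let $T_d$ be the Chebyshev polynomial. The closure of the affine hypersurface $T_d(x_1)+\cdots+T_d(x_{n+1})=-1$, which goes back to Chmutov, has
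$$
\binom{n+1}{n/2}\Big(\frac d2\Big)^{n/2+1}\Big(\frac d2-1\Big)^{n/2}
$$
nodes and no other singularities. It is nonrational by Theorem~\ref{theorem:main}. For $n=d=4$ this is a quartic 4-fold with $80$ nodes.
\end{example}

\begin{example}
For $4\leqslant m\leqslant d-1$ the hypersurface
$$
\sum_{i=1}^{n+1}2^{i}x_i^{m}\big(x_0^{d-m}-x_i^{d-m}\big)=0\subset\mathbb{P}^{n+1}
$$
has one singular point, which is ordinary of multiplicity $m$. Its blow up is an ample divisor on the blow up of $\mathbb{P}^{n+1}$, which gives $b_{n+1}=1$ for odd $n$. It is rational when $m=d-1$, and nonrational otherwise. Thus the bound $d-2$ is sharp.
\end{example}

The condition $b_{n+1}(X)=1$ is the analogue of the factoriality of a nodal quartic 3-fold. We do not know whether it is needed for $n\geqslant 5$, nor whether the restriction on triple points is needed.

We use the approach of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blow up formula. Formal monodromy was used as an obstruction to rationality in dimension at most $4$ by Cai and in \cite{CCKKM}, where the range $d>n/2+1$ is proposed for smooth hypersurfaces; see also \cite{CHL}. Symplectic transversality was applied to three-dimensional blow up centers in \cite[Chapter~5]{CKK}, and the comparison of a resolution with a smoothing by degeneration goes back to \cite{LR01}. The main difficulty here is that the resolution of $X$ need not be a nef divisor in the blow up of $\mathbb{P}^{n+1}$, so its quantum cohomology is unknown. We control it by a formal argument, without computing it.

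\section{The formula of Iritani.}

All pairings below have the form $(u(-z),u'(z))$. A simple pole means a pole of order at most one at $z=0$. We need the classical splitting lemma (cf. \cite{HYZZ}).

\begin{lemma}
\label{lemma:splitting}
Let $\Bbbk$ be a field of characteristic zero, let $\mathcal{O}$ be $\Bbbk$ or $\Bbbk[[\epsilon]]$, and let $\nabla=z\partial_z+z^{-1}C(z)$ act on a free $\mathcal{O}[[z]]$-module. A factorization over $\Bbbk$ of the characteristic polynomial of $C|_{z=\epsilon=0}$ into coprime factors induces a unique $\nabla$-invariant decomposition. It is respected by flat homomorphisms and by connections commuting with $\nabla$, and it is orthogonal for every flat pairing.
\end{lemma}

If $\Pi$ and $\Pi_0$ are self-adjoint projectors whose difference has positive valuation, then Kato's operator
\begin{equation}
\label{equation:Kato}
\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}
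\end{equation}
maps the image of $\Pi_0$ isometrically onto that of $\Pi$. It differs from $1$ by terms of positive valuation.

Let $W$ be a smooth variety, let $\mathcal{H}(W)$ be its space of rational Hodge classes, and let $\phi_j\in H^{2p_j}(W)$ be a basis of the Hodge classes of degree at least $4$. Let $\Lambda(W)$ be the domain of finite sums of homogeneous series $\sum c_{\beta,k}q^\beta t^k$ with complex coefficients. Here $\beta$ runs over numerical classes of effective curves, $\deg q^\beta=-K_W\cdot\beta$ and $\deg t_j=1-p_j$. Let $*$ be the quantum product at the point $\sum t_j\phi_j$. Put
$$
\kappa=\Big(-K_W+\sum(1-p_j)t_j\phi_j\Big)*\ ,\qquad \nabla=z\partial_z+\mu-z^{-1}\kappa,
$$
where $\mu$ acts on $H^k(W)$ as $(k-\dim W)/2$. The operator $\nabla$ preserves Hodge classes, the grading by $p-q$, and the Poincar\'e pairing.

Let $\mathbb{F}\supset\Lambda(W)$ be an algebraically closed field. By Lemma~\ref{lemma:splitting} the module $\mathcal{H}(W)\otimes\mathbb{F}[[z]]$ is a sum of \emph{blocks} $L_\lambda$, indexed by the eigenvalues of $\kappa$. Put $\nabla_\lambda=\nabla+\lambda/z$ and $\nu=n/2-1$. Let $g_\lambda$ be the multiplicity of $\lambda$ as an eigenvalue of $\kappa$ on $\bigoplus_{p-q=n-2}H^{p,q}(W)$. The number $n$ is fixed, whatever the dimension of $W$.

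\begin{definition}
\label{definition:essential}
The block $L_\lambda$ is \emph{essential} if $g_\lambda\geqslant 1$ and there are no $u,u'\in L_\lambda$, linearly independent modulo $z$, and $c\in\mathbb{F}$ such that
$$
(\nabla_\lambda-\nu)u=0,\qquad (\nabla_\lambda-\nu)(zu')=cu,\qquad c\ne 0\ \text{ if }\ g_\lambda\geqslant 2.
$$
\end{definition}

The kernel of $(\nabla_\lambda-\nu)^2$ is finite-dimensional and commutes with field extensions. Hence the number $\ess(W)$ of essential blocks does not depend on $\mathbb{F}$.

\begin{lemma}
\label{lemma:blow-up}
Let $\widetilde W$ be the blow up of $W$ in a smooth connected subvariety $Z$ of codimension $l\geqslant 2$. Then $\ess(\widetilde W)=\ess(W)+(l-1)\,\ess(Z)$.
\end{lemma}

\begin{proof}
Put $R=\mathbb{C}((\mathfrak{q}^{-1/(2l-2)}))[[Q,\tau]]$, where $Q$ stands for the Novikov variables of $W$ and $\tau\in H^*(\widetilde W)$. By \cite[Theorem~5.18]{Ir23}, the quantum connection of $\widetilde W$ at $\tau$ is isomorphic over $R[[z]]$ to the sum of that of $W$ at a point $\varsigma_0(\tau)$ and those of $Z$ at points $\varsigma_1(\tau),\ldots,\varsigma_{l-1}(\tau)$. The Novikov variable of a curve in $\widetilde W$ or $Z$ is sent to that of its image in $W$ times a power of $\mathfrak{q}$, and the map $\tau\mapsto(\varsigma_j)$ has invertible Jacobian. These data are equivariant for the Hodge group by \cite[Proposition~8 and Corollary~11]{Ir26}. So we may restrict all parameters to Hodge classes, and then the isomorphism preserves Hodge classes and the grading by $p-q$.

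Use the components of $\varsigma_j-\varsigma_j|_{Q=\tau=0}$ as coordinates in place of $\tau$. The $H^0$-component of $\varsigma_j$ is added to $\kappa$, and its $H^2$-component multiplies $q^\beta$ by $e^{\varsigma_j\cdot\beta}$. We get homomorphisms from $\Lambda(\widetilde W)$, $\Lambda(W)$ and $\Lambda(Z)$ to the domain $R$, and they are injective. This is clear for $\widetilde W$. For $W$ and $Z$, the terms of a series that have least degree with respect to an ample class of $W$ go to a finite sum of distinct exponentials with nonzero polynomial coefficients.

Finally, different summands have no common eigenvalues, because the $H^0$-components of the $\varsigma_j$ are independent variables. Thus the blocks of $\widetilde W$ are those of the $l$ summands.
\end{proof}

\section{The centers of blow ups.}

The purpose of this section is to establish the following fact.

\begin{theorem}
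\label{theorem:invariant}
The number $\ess(W)$ is a birational invariant of smooth $n$-folds.
\end{theorem}

By weak factorization \cite{AKMW} and Lemma~\ref{lemma:blow-up}, it suffices to show that $\ess(Z)=0$ when $\dim Z\leqslant n-2$. All the numbers $g_\lambda$ vanish unless $\dim Z=n-2$ and $p_g(Z)\geqslant 1$, so we assume this.

\begin{lemma}
\label{lemma:curve}
There is a nonzero class $\xi$ of a one-cycle on $Z$ such that all genus zero Gromov--Witten invariants of nonzero degree with an insertion $\xi$ vanish. If $p_g(Z)\geqslant 2$, it can be chosen with $K_Z\cdot\xi\ne 0$.
\end{lemma}

\begin{proof}
Let $A$ be very ample, and let $N_1,\ldots,N_k$ be the components of the negative part of the divisorial Zariski decomposition of $K_Z$. We use two of their properties (see \cite[III.1 and V.1]{Na04}, \cite[\S3]{Bo04}). Every prime divisor in the stable base locus of $K_Z+\epsilon A$ with $\epsilon>0$ is one of the $N_i$. An effective divisor supported on $\bigcup N_i$ is numerically equivalent to no other effective divisor.

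By the second property, the class of a divisor that moves in a pencil is not in the span of the $N_i$. Choose $\xi$ with $N_i\cdot\xi=0$ for all $i$, such that $K_Z\cdot\xi\neq0$ if $p_g(Z)\geqslant2$, and $A\cdot\xi\ne0$ otherwise.

Fix a class $\beta$ with $A\cdot\beta>0$ and a rational $\epsilon$ with $0<2\epsilon A\cdot\beta<1$. Let $B$ be the stable base locus of $K_Z+\epsilon A$. The image of $\xi$ in $H_2(Z,Z\setminus B;\mathbb{Q})\cong H^{2n-6}(B,\mathbb{Q})$ is zero. So a multiple of $\xi$ is represented by a closed oriented surface $\Sigma$ mapping to $Z\setminus B$.

Let $\omega$ be a K\"ahler form in the class $A$. Take $l$ such that $|l(K_Z+\epsilon A)|$ has base locus $B$, and let $l\eta$ be the pull back to $Z\setminus B$ of the Fubini--Study form. Let $J$ be an almost complex structure close to the complex structure, equal to it on a closed neighborhood of $B$ disjoint from $\Sigma$, and generic elsewhere. Then $\eta+\epsilon\omega$ tames $J$ on $Z\setminus B$.

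Let $C\not\subset B$ be a $J$-holomorphic sphere with $A\cdot C\leqslant A\cdot\beta$. It is holomorphic near $B$ and meets $B$ in finitely many points. The Poincar\'e--Lelong formula gives
$$
(K_Z+2\epsilon A)\cdot C\geqslant\int_C(\eta+\epsilon\omega)\geqslant 0,
$$
so $K_Z\cdot C\geqslant0$. Simple spheres of this kind with a marked point have expected real dimension at most $\dim_{\mathbb{R}}Z-4$. By transversality \cite[Chapter~3]{MS12}, none of them meets $\Sigma$. Hence no $J$-holomorphic stable map of genus zero and class $\beta$ meets $\Sigma$, and the symplectic invariants with an insertion $\xi$ vanish. They agree with the algebraic ones by \cite{LT99}.
\end{proof}

The variety $Z$ is not uniruled, so rational curves of bounded degree lie in a proper subvariety. Hence invariants of nonzero degree also vanish if they involve the point class $\mathrm{pt}$ or a class in $H^{n-2,0}(Z)$. Thus $\kappa$ kills $\mathrm{pt}$ and $H^{n-2,0}(Z)$, and $\kappa\xi=-(K_Z\cdot\xi)\mathrm{pt}$. The only block with $g_\lambda\ne0$ is $L_0$. It has $g_0=p_g(Z)$, it contains $\mathrm{pt}$ and $\xi$, and
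$$
(\nabla-\nu)\mathrm{pt}=0,\qquad(\nabla-\nu)(z\xi)=(K_Z\cdot\xi)\mathrm{pt}.
$$
So it is not essential, and Theorem~\ref{theorem:invariant} follows.

\section{Curves through the singular points.}

Let $X=\{f=0\}$ satisfy the hypotheses of Theorem~\ref{theorem:main}. Let $O_i$ be its singular points, $m_i$ their multiplicities, $V\to X$ their blow up, $E_i$ the exceptional divisors, and $H$ the hyperplane class. Put $h_i=-E_i$ and $a_i=n-m_i\geqslant r$. Then $V$ is smooth, $h^{p,0}(V)=0$ for $p>0$, and
$$
-K_V=rH+\sum a_ih_i.
$$
Call a class on $V$ \emph{outer} if it comes from the cohomology with compact support of $X\setminus\mathrm{Sing}(X)$.

\begin{lemma}
\label{lemma:cohomology}
The space $\mathcal{H}(V)$ is spanned by the classes $H^k$, $h_i^k$ and a subspace $P\subset H^n(V,\mathbb{Q})$ orthogonal to them, on which the intersection form is definite. The classes $H^k$ with $k\geqslant1$ and the classes in $P$, $H^{n-1,1}(V)$ and $H^{1,n-1}(V)$ are outer.
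\end{lemma}

\begin{proof}
The sequence $H^k(X)\to H^k(V)\to\bigoplus H^k(E_i)$ is exact. For $k\geqslant n$ the space $H^k(E_i)$ is zero or spanned by a power of $h_i$. For even $k>n$ the space $H^k(X)$ is spanned by a power of $H$, by \cite[Theorem~5.2.11]{Di92} and our assumption on $b_{n+1}(X)$. This describes $H^k(V)$ for even $k>n$, and by duality for even $k<n$. It follows that $P$ is killed by all divisors, so it is definite by the Hodge--Riemann relations. The listed classes are outer because they restrict to zero on every $E_i$.
\end{proof}

\begin{lemma}
\label{lemma:Hodge-number}
We have $h^{n-1,1}(V)\geqslant1$, and the inequality is strict if $r<d$.
\end{lemma}

\begin{proof}
Consider the normal sequence of $V$ in the blow up of $\mathbb{P}^{n+1}$, twisted by $K_V$. It gives a map to $H^1(T_V\otimes K_V)=H^{n-1,1}(V)$ from the space $U$ of forms of degree $d-r$ having multiplicity at least $2m_i-n$ at every $O_i$. The kernel has dimension at most $h^0(T_{\mathbb{P}^{n+1}}(-r)|_X)$, which is $0$ for $r\geqslant2$ and $n+2$ for $r=1$.

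Since $m_i-r\geqslant 2m_i-n$, the space $U$ contains all partial derivatives of $f$ of order $r$. If $r<d$ they are not all proportional, because $f$ is not a power of a linear form. This settles the case $r\geqslant2$.

Let $r=1$. A point of multiplicity $n-1$ can occur only for $n\geqslant5$, and it is unique, since $X$ would be singular along a line through two of them. The space $U$ contains the second derivatives of $f$ multiplied by linear forms, where the forms must vanish at this point if it exists. Hence $\dim U\geqslant 2(n+1)-1\geqslant n+4$.
\end{proof}

Let $Y$ be a smooth hypersurface of degree $d$ close to $X$. An outer class, with a chosen lift to compact support, defines a class on $Y$. The class $H^k$ gives $H^k$, and the other classes of Lemma~\ref{lemma:cohomology} give primitive classes. Write $q^\beta=Q^{H\cdot\beta}\prod q_i^{h_i\cdot\beta}$, and let $\langle\cdots\rangle^V_b$ be the coefficient of $Q^b$ in $\sum_\beta\langle\cdots\rangle_{0,\beta}^Vq^\beta$.

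\begin{lemma}
\label{lemma:degeneration}
Let $\gamma\in H^{2p}(V)$ be outer, $b\geqslant1$ and $p+k\geqslant rb+n-2$. Then $\langle\gamma\psi^k\rangle_b^V=\langle\gamma\psi^k\rangle_b^Y$. If $r=1$ and $\gamma,\gamma'\in H^n(V)$ are outer, then $\langle\gamma,\gamma'\rangle_1^V=\langle\gamma,\gamma'\rangle_1^Y$.
\end{lemma}

\begin{proof}
We use two degenerations. The first is that of $V$ to the normal cone of $E=\sum E_i$. For the second, take the family $f+t^lg=0$, where $g$ is general and $l$ is a common multiple of the $m_i$. Blow up its singular point over $O_i$ successively $l/m_i$ times. The total space becomes smooth. The central fiber is reduced with normal crossings, and it consists of $V$ and a chain of smooth varieties attached along each $E_i$.

In both cases $\gamma$ extends to the total space over a small disc, and it vanishes on the components other than $V$. The degeneration formula \cite{Li02}, \cite{AF16} expresses each invariant as a sum over trees. The vertex carrying the marked point contributes a relative invariant of $(V,E)$ of some degree $b'\leqslant b$, with contact orders $k_j\geqslant1$ along divisors $E_{i_j}$. Its virtual dimension is
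$$
n-2+rb'-\sum_j\big(a_{i_j}k_j+k_j-1\big),
$$
and this must be at least $p+k$. Therefore $b'=b$ and there are no contact points. So the tree has one vertex, $E_i\cdot\beta=0$ for all $i$, and both invariants equal the same relative invariant.

For the second claim, a vertex of degree zero with a contact point is contracted to a singular point of $X$, so it can not carry an outer class. Hence both marked points lie on the only vertex of positive degree, and the same count applies.
\end{proof}

Put $K=\mathbb{R}(q_i,t_j')$ and $F=K((Q))$. The substitution $t_j=Q^{n+2}t'_j$ embeds $\Lambda(V)$ into $F\otimes_{\mathbb{R}}\mathbb{C}$. Indeed, $E_i\cdot\beta\leqslant H\cdot\beta$ for effective $\beta$, so a homogeneous series has finitely many terms with a given power of $Q$. On $\mathcal{H}(V)\otimes F[[z]]$ we get commuting connections
$$
D_0=Q\partial_Q+z^{-1}\Big(H+(n+2)\sum t_j\phi_j\Big)*\ ,\quad D_i=q_i\partial_{q_i}+z^{-1}h_i*\ ,\quad D=\nabla+rD_0 .
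$$
They have simple poles and preserve the pairing.

We need two classical equations. Put $\lambda_0=-d!\,Q$ if $r=1$, and $\lambda_0=0$ otherwise. By Givental's theorem \cite{Gi96}, the operator $\theta=Q\partial_Q+z^{-1}(H*{}-\lambda_0)$ on the small quantum cohomology of $Y$ satisfies
\begin{equation}
\label{equation:global}
(z\theta)^{n+1}1=dQ\prod_{k=1}^{d-1}(dz\theta+kz)\,1.
\end{equation}

On $V$ at $Q=0$ only curves in the $E_i$ contribute. So outer classes are multiplied classically, and the span $R_i$ of $h_i,\ldots,h_i^n$ is invariant. These curves are counted by the theory of $\mathbb{P}^n$ twisted by $\mathcal{O}(m_i)$ and $\mathcal{O}(-1)$. By the quantum Lefschetz and Serre theorems \cite{CG07}, the coefficient of $q_i^l$ in the $J$-function is
$$
\prod_{k=1}^{m_il}(m_ih_i+kz)\prod_{k=0}^{l-1}(-h_i-kz)\Big/\prod_{k=1}^{l}(h_i+kz)^{n+1}.
$$
There is no mirror map, because this is $O(z^{-2})$ for $l\geqslant1$. Thus at $Q=0$ we have
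\begin{equation}
\label{equation:local}
(zD_i)^{n-1}h_i\equiv-m_iq_i\prod_{k=1}^{m_i-1}(m_izD_i+kz)\,h_i\pmod{H^n}.
\end{equation}

\begin{lemma}
\label{lemma:eigenvalue}
If $L_\lambda$ is a block of $V$ with $g_\lambda\geqslant1$, then the $Q$-adic valuation of $\lambda-r\lambda_0$ is greater than $1/r$.
\end{lemma}

\begin{proof}
On $H^{n-1,1}(V)$ the operator $\kappa$ vanishes modulo $Q$, which suffices for $r\geqslant2$. Let $r=1$. By Lemma~\ref{lemma:degeneration} it is enough to recall why $H*$ equals $\lambda_0$ on the primitive cohomology of $Y$. It is a scalar, since the monodromy is irreducible. By \eqref{equation:global}, the only other possible value is a simple eigenvalue on the span of the $H^k$. Its eigenspace would be an algebra spanned by its unit and the primitive classes. On this algebra the trace of multiplication would be a nonzero multiple of $\int_Y$, by monodromy invariance. But for $0\ne\gamma\in H^{n-1,1}(Y)$ the element $\gamma*\bar\gamma$ is nilpotent and has nonzero integral.
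\end{proof}

\section{Strings.}

Let $p(T)$ be a monic polynomial of degree $\ell$. The \emph{string} of $p$ is the free $K[z]$-module with basis $e_j=(zT)^j$, $0\leqslant j<\ell$, inside $K[z,T]/(p)$. The operator $T$ has a simple pole on it, and the residue is one nilpotent Jordan block. Put
$$
p_\ell(T)=\prod_{k=1}^{\ell}\Big(T+\frac{k}{\ell+1}\Big).
$$

We shall give half-integer \emph{weights} $w$ to basis vectors, always with $w(e_{j+1})=w(e_j)+1$ along a string. A \emph{term} is an elementary matrix $e\mapsto cz^kQ^be'$ with $c\in K$. Its \emph{order} is $o=k+w(e')-w(e)$. For instance, $T$ has order zero. A matrix is \emph{regular} if it has no pole at $z=0$.

\begin{lemma}
\label{lemma:hypergeometric}
Let $\deg z=1$ and $\deg q=a\geqslant1$. Let $\mathcal{M}$ be a graded $\mathbb{Q}[q^{\pm1},z]$-module with a connection $\theta$ along $q\partial_q$, a basis $(z\theta)^je$ for $0\leqslant j<\ell+a$, and a relation
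$$
(z\theta)^{\ell+a}e=c\,qz^\ell p_\ell(\theta)e,\qquad c\in\mathbb{Q}^*.
$$
Suppose that $\mathcal{M}$ has a perfect flat pairing with $((z\theta)^je,(z\theta)^ke)$ of degree $j+k+1-\ell-a$. Let $\mathcal{M}_0$ be the summand of its $z$-adic completion on which $z\theta$ is nilpotent modulo $z$. Then $\mathcal{M}_0$ has a basis $e_0,\ldots,e_{\ell-1}$ such that $\deg e_j=\deg e+j$, the matrix of $\theta$ is that of $T$ on the string of $p_\ell$ plus terms of positive order, and
\begin{equation}
\label{equation:pairing}
(e_j,e_k)\in\mathbb{Q}\,q^{-1}z^{j+k+1-\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Put $y=z^a/q$. The operator $p_\ell(\theta)-c^{-1}y\theta^{\ell+a}$ has formal solutions $y^{k/(\ell+1)}(1+O(y))$ for $1\leqslant k\leqslant\ell$. So it has a monic right factor $p_\ell(\theta)+O(y)$ of order $\ell$ over $\mathbb{Q}[[y]]$. This factor defines a quotient of rank $\ell$ on which $z\theta$ is nilpotent modulo $z$. The quotient is $\mathcal{M}_0$, and $\theta$ has the required matrix in the basis $e_j=(z\theta)^je$.

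By homogeneity $(e_j,e_k)=q^{-1}z^{j+k+1-\ell}g_{jk}(y)$ for a matrix $g$ of Laurent series. Its lowest part, say of degree $s$ in $y$, is a flat pairing on the string. So $-1-s$ is a sum of two roots of $p_\ell$, and $s=0$. The pairing is perfect, so $g(0)$ is invertible. Thus the pairing differs from its lowest part by a self-adjoint operator $1+G$, where $G$ is regular and has positive order. It remains to change the basis by $(1+G)^{-1/2}$.
\end{proof}

Fix an ordering of the field $K$. A \emph{model} is an $F[[z]]$-module with commuting connections $D_0$, $D_i$, $D$ along $Q\partial_Q$, $q_i\partial_{q_i}$, $z\partial_z+rQ\partial_Q$ and a perfect flat pairing, which is an orthogonal sum of some of the following summands. Connection matrices that are not mentioned are zero.
\begin{itemize}
\item One \emph{main string}, on which $D_0$ has matrix $T$ and $D$ has matrix $\mathrm{diag}(j-n/2)$. Either it is \emph{long}, with $p=T^{n+1}$ and the Poincar\'e pairing of the classes $H^j$, or it is \emph{short}, with $p=p_{d-1}$ and the pairing \eqref{equation:pairing} for $q=Q$.
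\item For a point $O_i$ with $m_i\geqslant3$, the \emph{local string} of $p_{m_i-1}$, with the pairing \eqref{equation:pairing} for $q=q_i$. On it $D_i$ has matrix $T$ and $D$ has matrix $\mathrm{diag}(j+1-n/2)-a_iT$.
\item The summand of \emph{singles}, which comes from a $K$-vector space with a definite form. On it the $D_i$ have matrices over $K$, and all weights are equal.
\end{itemize}

The \emph{center} of a summand is the average of its weights. Passing to the adjoint of a term from $S$ to $S'$ adds $2(\mathrm{center}(S)-\mathrm{center}(S'))$ to its order. We require two things of the weights.
\begin{itemize}
\item[(W1)] The top weight of the main string exceeds all weights of the other summands by at least $1$, and its center does not exceed their centers.
\item[(W2)] If $S\ne S'$ are not main, the top weight of $S'$ exceeds the bottom weight of $S$ by at least $1$.
\end{itemize}

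For a matrix $\varphi$, let $\delta\varphi$ be the collection of its commutators with the connections of the model. This is the first differential of their Koszul complex. If each end of a term lies in the main string or in the singles, then $[D,\cdot]$ multiplies the term by a number, which we denote by $\chi$.

\begin{lemma}
\label{lemma:cocycle}
Let $\Omega$ be a one-cocycle with simple poles, whose terms go from a summand $S$ to a summand $S'$ and have the same exponent $b$ and the same order $o<0$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] neither summand is main and $b\neq0$, or both are main and $\chi\ne0$;
\item[(b)] $S'$ is main, $b\ne0$ if it is long, and either $S$ is a local string, or $S$ consists of singles and $\chi\ne0$.
\end{itemize}
Then there is a unique $\varphi$ of the same exponent and order with $\Omega=\delta\varphi$, and
\begin{equation}
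\label{equation:primitive}
\varphi=\varphi_++z^{-1}Q^bM,
\end{equation}
where $\varphi_+$ is regular, $M=0$ unless $S=S'$ and $o=-1$, and $M$ is a scalar if $S$ is a string.
\end{lemma}

\begin{proof}
In each case one of the commuting operators is invertible on matrices of the given exponent and order. This gives existence and uniqueness of $\varphi$.

In case (a) that operator is a nonzero scalar, so $\varphi$ has a simple pole. Its residue $M$ changes weights by $o+1<1$. Since $\delta\varphi$ has no double pole, $M$ commutes with the residue of $T$ on each string separately. If $S\ne S'$, this forces $M$ to go from the bottom of $S$ to the top of $S'$, so $M=0$ by (W2). If $S=S'$ is a string, then $M$ is a polynomial in the Jordan block, hence a scalar.

In case (b), let $\ell$ be the length of $S'$. The operator $[D_0,\cdot]$ is $b+T$, which is invertible since $b\in\mathbb{Z}$. Let $\Theta$ be $[D_i,\cdot]$ if $S$ is the local string of $O_i$, and $\chi$ otherwise. It acts only on the source and on the coefficients. It is injective, because $q_i\partial_{q_i}$ has only integer eigenvalues on $K$.

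Write $\varphi=Q^b\sum z^{-j}e_j\otimes\psi_j$, where the $\psi_j$ are linear forms on $S$. The simple poles mean that $\Theta\psi_j$ is divisible by $z^{j-1}$. In particular $z^{2-\ell}e_{\ell-2}\otimes\Theta\psi_{\ell-1}$ is regular and has order $o<0$. It vanishes by (W1), so $\psi_{\ell-1}=0$. Now the simple pole of $(b+T)\varphi$ says that $\psi_{j-1}+b\psi_j$ is divisible by $z^{j-1}$. By descending induction $\psi_j$ is divisible by $z^j$, so $\varphi$ is regular.
\end{proof}

The proof of (b) also applies to the string of length one attached to a node.

A \emph{perturbation} of a model is another collection of commuting connections with simple poles that preserves the same pairing. Write its difference from the model as $\Gamma+\Omega$. Here $\Gamma=0$ unless the main string is long. In that case we identify the string with the span of the classes $H^j$ on $Y$, and $\Gamma$ consists of the small quantum corrections of $Y$. These terms have order $-rb$. For $\sigma>0$ define the valuation of a term by
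$$
\val_\sigma=b+\sigma o+\varepsilon\Big(1-\frac1{2r}\Big).
$$
Here $\varepsilon=1$ for terms from a short main string to another summand, $\varepsilon=-1$ for terms in the opposite direction, and $\varepsilon=0$ otherwise. The valuation of a matrix is the minimum over its terms.

Suppose that $\val_\sigma(\Gamma)\geqslant0$ and $\val_\sigma(\Omega)=0$, and that all terms of $\Omega$ of valuation zero have negative order. We call such terms \emph{critical}. The following procedure is the \emph{reduction at $\sigma$}.

The critical terms of largest order form a cocycle, as one sees from the part of the commutation relations with this order and valuation zero. Suppose that this cocycle equals $\delta\varphi$ with $\varphi$ as in \eqref{equation:primitive}. Since $\Omega$ is skew-adjoint, $\varphi_+$ can be completed to a regular skew-adjoint matrix by adding terms of positive valuation. Conjugate the connections by the exponential of this matrix. This preserves the pairing, removes $\delta\varphi_+$, and changes only terms of positive valuation or of smaller order.

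We keep $\delta(z^{-1}Q^bM)$ and pass to the next order. The kept part does not affect the later cocycle equations. Indeed, the commutators of its components go from singles to singles, and there $\Omega$ has no terms of order less than $-1$. Orders are bounded below, so after finitely many steps
\begin{equation}
\label{equation:reduction}
\val_\sigma\big(\Omega-\delta(z^{-1}Q^{\sigma}M)\big)>0.
\end{equation}
Here $M=0$ unless $\sigma\in\mathbb{Z}$. The operator $M$ is a scalar on each string. On the singles it is self-adjoint, hence semisimple.

Terms from the main string to another summand need no separate check in this procedure. By (W1), the adjoint of such a term has smaller valuation, or has the same valuation and order. (For a short string the adjoint has exponent $b+1$.) The first case can not occur for a critical term, and in the second we take the adjoint of \eqref{equation:primitive}.

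\section{The proof of Theorem~\ref{theorem:main}.}

Suppose that $V$ is birational to $W\times\mathbb{P}^1$ with $W$ smooth. Then $h^{p,0}(W)=0$ for $p>0$, so $W\times\mathbb{P}^1$ has no classes with $p-q=n-2$. Theorem~\ref{theorem:invariant} gives $\ess(V)=0$. We describe the blocks of $V$ and derive a contradiction.

\smallskip
\emph{Step 1. The starting model.} Let $L\subset\mathcal{H}(V)\otimes K[[Q,z]]$ be the summand on which $\kappa$ is nilpotent modulo $Q$. By \eqref{equation:local}, Lemma~\ref{lemma:hypergeometric} applies to $R_i/H^n$ with $\ell=m_i-1$ and $a=a_i$. Hence $L|_{Q=0}$ has a basis made of the projection $e_0\in1+\sum R_i$ of the unit, the classes $e_j=H^j$ for $1\leqslant j\leqslant n$, a basis of $P$, and lifts of the bases given by that lemma. Adding multiples of $H^n$ to $e_0$ and to the lifts, we make $e_0$ isotropic and orthogonal to the lifts. Extend this basis to $L$ by \eqref{equation:Kato}.

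Each node contributes one vector, whose square is a nonzero rational multiple of $q_i^{-1}$. Order $K$ so that these squares and the form on $P$ have the same sign, and declare these vectors and $P$ to be the singles. Then $L$ is a perturbation of a model with long main string. By the hypotheses of Theorem~\ref{theorem:main}, singles and local strings of length $2$ do not occur together.

We use two systems of weights. For the \emph{centered} weights all centers are zero. For the \emph{aligned} weights, $H^n$ has weight $1/2$ and the top of each local string has weight $-1$. The singles then have weight $w_s=-2$ if $X$ has a point of multiplicity at least $4$, which forces $n\geqslant5$ and $d\geqslant6$. Otherwise they have weight $w_s=-1$. Both systems satisfy (W1) and (W2).

In both systems, all weights outside the main string lie strictly between $w(e_0)+1$ and $w(H^n)-1$. At $Q=0$ the terms of $\Omega$ either come from Lemma~\ref{lemma:hypergeometric}, or go from $e_0$ to a lift or to $H^n$, or go from a lift to $H^n$. They all have positive order. Thus $\val_\sigma(\Omega)>0$ for small $\sigma>0$.

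\smallskip
\emph{Step 2. Centered weights.} Increase $\sigma$ up to $1/r$, and perform the reduction whenever $\val_\sigma(\Omega)$ reaches zero. Critical terms have $1\leqslant b\leqslant n+1$, so this happens finitely many times. Lemma~\ref{lemma:cocycle} covers all cocycles except those from the main string to itself or to $P$, and their adjoints. Write such a cocycle as $\delta\varphi$, which is possible since $b\ne0$. Let us show that $\varphi$ is regular.

Let $\Phi=1+O(Q)$ be the solution of $\Phi D_0=(Q\partial_Q+H/z)\Phi$, and let $\iota\in L$ be the projection of the unit. Then $\Phi\iota$ is the projection to $L|_{Q=0}$ of the $J$-function of $V$. So for $\gamma=H^p$ with $p\geqslant1$, and for $\gamma\in P$, we have
$$
(\gamma,\Phi\iota)\equiv\int_V\gamma+\sum_{b\geqslant1,\ k\geqslant0}Q^bz^{-k-2}\langle\gamma\psi^k\rangle_b^V\pmod{Q^{n+2}}.
$$
For $\Omega=0$ the same construction, applied to $e_0$, gives the $J$-function $J_Y$ of $Y$. It has no primitive components, by monodromy invariance. A summand above with $\gamma$ of degree $2p$, viewed as a term starting at $e_0$, has order $n-p-k-2$. By Lemma~\ref{lemma:degeneration}, the components of $\Phi\iota-J_Y$ along $e_0,\ldots,e_{n-1}$ and $P$ have positive valuation modulo $Q^{n+2}$.

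On the other hand, $\iota-e_0$ has positive valuation, since $e_0$ has the lowest weight. Solving for $\Phi$ recursively in $Q$, we see that the part of $\Phi\iota-J_Y$ of valuation zero and exponent $b$ is $\varphi e_0$. Hence $\varphi e_0$ is a multiple of $H^n$.

The matrix $(bz+H)\varphi-\varphi H$ is regular, so $\varphi e_j\equiv(bz)^j\varphi e_0$ modulo regular vectors. Thus the polar part of $\varphi$ takes values in the line of $H^n$. It is skew-adjoint, so it kills $e_1$, and therefore $z\varphi e_0$ is regular. But a term from $e_0$ to $H^n$ with a simple pole has positive order. So $\varphi e_0=0$ and $\varphi$ is regular.

We arrive at \eqref{equation:reduction} for $\sigma=1/r$, where $M=0$ if $r\geqslant2$.

\smallskip
\emph{Step 3. Aligned weights.} Repeat the process with the aligned weights, again from small $\sigma$ up to $1/r$. The conjugations now involve only terms of positive centered valuation at $1/r$, so the conclusion of Step 2 is preserved. Therefore no term from the main string to itself is critical. For a term from the singles to the main string, $\chi$ is $r$ times this centered valuation, so $\chi>0$. Thus Lemma~\ref{lemma:cocycle} covers everything, and we get \eqref{equation:reduction} for the aligned weights at $\sigma=1/r$.

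Rescale $z$ by $Q^\sigma$, and rescale the basis by powers of $Q$, so that $\val_\sigma$ becomes the $Q$-adic valuation. Apply Lemma~\ref{lemma:splitting} with $\epsilon$ a root of $Q$. Let $L'$ be the summand that belongs to the eigenvalues $\lambda$ with $\lambda-r\lambda_0$ of valuation greater than $1/r$. It is defined over $F$ by uniqueness. By Lemma~\ref{lemma:eigenvalue} it contains every block with $g_\lambda\geqslant1$.

Use \eqref{equation:Kato} to identify $L'$ with the corresponding summand for the part of valuation zero, and subtract the scalar $\delta(\lambda_0/z)$. By \eqref{equation:global} and Lemma~\ref{lemma:hypergeometric}, the long main string contributes a short one, up to terms of positive order. Give its top weight $0$, and keep the other weights. This raises the weight of each $e_j$ by $r-1/2$, which the last summand in the definition of $\val_{1/r}$ compensates.

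The short string has center $-(d-2)/2$, and a local string has center $-m_i/2$. So (W1) holds, because $d\geqslant4$ and $m_i\leqslant d-2$. Thus $L'$ is a perturbation of a model with short main string, and $\val_{\sigma_0}(\Omega)>0$ for a rational $\sigma_0$ slightly greater than $1/r$.

\smallskip
\emph{Step 4. Large $\sigma$.} Increase $\sigma$ from $\sigma_0$ to infinity, and reduce whenever $\val_\sigma(\Omega)$ reaches zero. Lemma~\ref{lemma:cocycle} always applies. Indeed, a critical term between summands that are not main has $b=-\sigma o>0$. A critical term from the main string to itself has $\chi=o+rb>0$. One from the singles to the main string has $o+rb>r-1/2$, so
$$
\chi=o+rb+n/2-r+w_s>(n-1)/2+w_s\geqslant0.
$$

Whenever $M\neq0$ in \eqref{equation:reduction}, split the module as in Step 3. Take one summand for each eigenvalue $c\in K$ that $M$ has on a string, and one for all the remaining eigenvalues. The last summand consists of singles, and we put it aside. In each of the others subtract the scalar $\delta(cQ^\sigma/z)$. Since $M$ is semisimple, we again have a perturbation of a model with $\val_\sigma(\Omega)>0$, and we continue with it.

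Only finitely many proper splittings can occur. The critical values of $\sigma$ form a discrete set, since orders are half-integers bounded below. A conjugation performed at $\sigma$ differs from $1$ by terms with $\val_{\sigma_0}\geqslant(\sigma-\sigma_0)/2$. So the product of the conjugations converges, and so does the sum of the subtracted scalars.

In the limit, $L'$ is an orthogonal sum of modules with disjoint spectra, of two kinds:
\begin{itemize}
\item modules on which the pairing is definite;
\item perturbations of models, up to a scalar, such that $\val_{\sigma_0}(\Omega)>0$ and $\Omega$ has no terms of negative order.
\end{itemize}
Exactly one of them contains the main string.

\smallskip
\emph{Step 5. The contradiction.} Let $L_\lambda$ be a block with $g_\lambda\geqslant1$. It is not essential, so there are $u$, $u'$ and $c$ as in Definition~\ref{definition:essential}.

Suppose that $L_\lambda$ lies in a module of the first kind. Then $\lambda$ belongs to the real closure of $F$, since $\kappa$ is self-adjoint. Replacing $u$ by its real or imaginary part, we may assume that $u$ is real and not divisible by $z$. But $z\partial_z(u,u)=2\nu(u,u)$, so $(u,u)$ vanishes at $z=0$. This contradicts definiteness.

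Thus $L_\lambda$ lies in a module of the second kind. There the residue of $D-rD_0$ raises weights, so it is nilpotent. Hence this module, with scalars extended to $\mathbb{F}$, is $L_\lambda$, and $D-rD_0=\nabla_\lambda$ on it. Give $z^ke$ the weight $k+w(e)$, which is an integer. This defines a decreasing filtration of $L_\lambda[z^{-1}]$ preserved by $\nabla_\lambda$ and $D_0$. Let $\mathrm{Gr}_w$ be its graded pieces.

The action of $\nabla_\lambda$ on $\mathrm{Gr}_w$ is conjugate to that of the model. Indeed, the roots of $p_{d-1}$ lie in $(-1,0)$, so the commutator with the model operator $D_0$ is invertible on terms of order zero and positive valuation. By successive approximation we can conjugate $D_0$ on $\mathrm{Gr}_w$ to the model. After that, the difference between $\nabla_\lambda$ and the model commutes with $D_0$ and has positive valuation, so it vanishes.

Therefore $\nabla_\lambda$ is semisimple on $\mathrm{Gr}_w$, and its eigenvalues are $w+n/2-\rho$, where
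\begin{equation}
\label{equation:exponents}
\rho=\frac{rk}{d}\ \ (0<k<d),\qquad \rho=\frac{a_ik}{m_i}\ \ (0<k<m_i),\qquad \rho=\frac n2+w_s
\end{equation}
for the main string, the local strings and the singles respectively. All these numbers are positive.

The elements $u$ and $zu'$ are killed by $(\nabla_\lambda-\nu)^2$. So their weights are integers of the form $\rho-1$, and hence nonnegative. Modulo $z$, an element of nonnegative weight is a multiple of the top vector $e_{d-2}$ of the main string. Since $u$ and $u'$ are independent modulo $z$, the block $L_\lambda$ contains the main string, and both $u$ and $zu'$ have weight exactly $0$. Their classes in $\mathrm{Gr}_0$ are independent, because only the first involves $e_{d-2}$. Semisimplicity now gives $c=0$, so $g_\lambda=1$. It also shows that the value $\rho=1$ occurs at least twice in \eqref{equation:exponents}.

Only one block contains the main string, so $h^{n-1,1}(V)\leqslant1$. By Lemma~\ref{lemma:Hodge-number}, a block with $g_\lambda\geqslant1$ does exist, and $r=d$. Then $a_i\geqslant d>m_i$ and $n/2+w_s\geqslant2$, so $\rho=1$ occurs only once. This contradiction completes the proof of Theorem~\ref{theorem:main}.

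\end{document}
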